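# Correlations as means, from a single observation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We observe one centered Gaussian vector in $\mathbb R^n$ whose covariance matrix, or inverse covariance matrix, is unknown and lies in a given linear space. We show that this experiment can be converted into an observation of the unknown matrix in additive Gaussian noise, and back, at the cost of an arbitrarily small fraction of the Fisher information. The conversions run in polynomial time and have polynomially small error in total variation. We assume that the matrix is well conditioned and that Gaussian noise on the linear space is polynomially small in operator norm. No independence or stationarity is needed, and there may be as many as $n^{1-\delta}$ parameters. As an application, detecting a faint textured object in a textured background has the same threshold, constant included, as detecting an elevated mean over the same class of regions.

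## 1. Introduction

This paper studies the following question. A single high-dimensional Gaussian vector is observed, and the object of interest is hidden in its correlations. Can the problem be replaced by one in which the object is added to the mean of a vector with known covariance? The question arises for textures in images and for time series whose dependence changes over time. Arias-Castro, Bubeck and Lugosi [2] developed the analogy between detecting correlations and detecting means for equicorrelated sets. They singled out general correlation structures, such as a textured object in a textured background, as an open challenge. We show that for a large family of such structures the analogy is an equivalence.

### 1.1. Setting and notation

We write $|\cdot|$ for the Euclidean or Frobenius norm and $\|\cdot\|$ for the operator norm. Let $\mathcal V$ be a linear space of symmetric $n\times n$ matrices with orthonormal basis $A_1,\dots,A_p$. We identify $\mathcal V$ with $\mathbb R^p$, and quadratic forms on $\mathcal V$ with symmetric operators. The letter $W$ denotes a standard Gaussian element of $\mathcal V$. Our assumption is that, for a fixed $\delta>0$,
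$$v:=\Big\|\sum_{j=1}^p A_j^2\Big\|=\|\mathbb E W^2\|\le n^{-\delta}.\tag{1.1}$$
Taking traces gives $p\le nv$.

Fix $0<a<b$ and a known matrix $\theta_0$ with $aI\preceq\theta_0\preceq bI$. The parameter set is
$$\Theta=\{\theta\in\theta_0+\mathcal V:\ aI\preceq\theta\preceq bI\}.$$
In the experiment $\mathcal P$ we observe a single vector $X\sim\mathcal N(0,\Sigma)$. Either $\Sigma=\theta$ (the *covariance model*) or $\Sigma=\theta^{-1}$ (the *precision model*, which includes Markov random fields). Here are some examples.

- *Textures.* Divide the torus $(\mathbb Z/\sqrt n\,\mathbb Z)^2$ into $\ell\times\ell$ tiles, and let $i(x)$ be the tile containing pixel $x$. Fix a finite set of lags $\mathcal R\subset\mathbb Z^2$ with $\mathcal R\cap(-\mathcal R)=\{0\}$. Each tile has its own coefficients $\beta_i\in\mathbb R^{\mathcal R}$, and
$$\theta(\beta)=\sum_x\sum_{y\in\mathcal R}\beta_{i(x),y}\,(e_xe_{x+y}^T+e_{x+y}e_x^T).\tag{1.2}$$
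Here $v=O(\ell^{-2})$. The tiles are not independent.
- *Stationary sequences.* For Toeplitz matrices with $p\le n/2$ free diagonals, $v=O(p/n)$.
- *Flat bases.* More generally, if $\|A_j\|^2=O(1/n)$ for all $j$, then $v=O(p/n)$. Thus (1.1) allows $p$ of order $n^{1-\delta}$.
- *Independent samples.* For $\mathcal V=\{I_m\otimes H\}$, with $H$ an arbitrary symmetric $d\times d$ matrix, $v=(d+1)/(2m)$.

In both models the Fisher information is the quadratic form
$$\mathcal I_\theta(H)=\tfrac12|\theta^{-1/2}H\theta^{-1/2}|^2,\qquad H\in\mathcal V.$$
It depends on $\theta$, so the Gaussian experiment that matches $\mathcal P$ needs a pilot estimate. Throughout, except in Lemma 2.2,
$$h=n^{-\delta/20},\qquad\sigma=1/h,\qquad r=h^8,\qquad\text{so that }\sqrt v\le h^{10}.$$
In the experiment $\mathcal G_t$ we observe $\hat\theta=\theta+\sigma W$ and then, given $\hat\theta$,
$$Y\sim\mathcal N\big(\theta,(t\,\mathcal I_{\hat\theta})^{-1}\big)\quad\text{in }\theta_0+\mathcal V .$$
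If the spectrum of $\hat\theta$ is not contained in $[a/2,2b]$, we use $\mathcal I_{\theta_0}$ instead. The pilot carries vanishing information, and its role is to set the noise level.

For two experiments, we write $\mathcal E\rightsquigarrow\mathcal F$ if the following holds for every $D>0$. There is a randomized polynomial-time algorithm, not depending on $\theta$, that turns the data of $\mathcal E$ into a variable within total variation $O(n^{-D})$ of the data of $\mathcal F$, uniformly in $\theta$. Algorithms are given $\theta_0$ and a basis of $\mathcal V$, and may use real arithmetic, spectral decompositions and Gaussian variables.

**Remark (Scope).** The equicorrelated model of [2] does not satisfy (1.1). A contaminated set there has one dominant eigenvector, so $v\ge1/2$, and the log-likelihood ratio contains a $\chi^2_1$ term. Condition (1.1) describes correlations that are spread over many directions, as they are in textures.

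### 1.2. Relation to previous work

The detection-of-means problem over general classes of sets is studied in [1], and sharp thresholds for sparse alternatives are found in [9, 13]. The detection of a piece of a Markov random field is treated in [3]. There the background is white noise, the bounds match up to constant factors, and exact first-order results are named as an open problem.

Comparing experiments by simulation goes back to Blackwell and Le Cam [17]. Golubev, Nussbaum and Zhou [12] proved that stationary Gaussian sequences with smooth spectral density are asymptotically equivalent to white noise. The closest work is that of Butucea, Meister and Rohde [7]. They consider one observation from the covariance model with a flat basis, and prove asymptotic equivalence with a Gaussian mean model when $p^{10}\log n=o(n)$. They also localize with a noisy pilot. Their equivalence loses no information, whereas ours loses an arbitrarily small fraction. In exchange, $p$ may be almost linear in $n$.

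The proof in [7] rests on a central limit theorem in total variation, and such a theorem fails in our range. For independent samples it requires $m\gg d^3$ [6, 14]. Reductions that go beyond this barrier for sparse rank-one signals are given in [4, 5], and they rely on having many independent samples.

Several of our tools have precedents. We extract Gaussian noise by reversing a noising process, as in [11, 10]. Evaluating multilinear forms at independent estimates is a known way of removing bias [15]. Lemma 2.1 is a restricted isometry estimate in the spirit of [16]. The problem of passing from a Gaussian observation of a scalar mean to a Gaussian observation of a nonlinear function of it is studied in [18].

### 1.3. Contribution and content of the paper

Our main result is that, under (1.1), in both models and for every fixed $\varepsilon\in(0,1)$,
$$\boxed{\ \mathcal G_{1+\varepsilon}\ \rightsquigarrow\ \mathcal P\ \rightsquigarrow\ \mathcal G_{1-\varepsilon}\ }\tag{1.3}$$
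The conversions do not depend on the decision problem. Hence (1.3) transfers minimax and Bayes risks in both directions, for every subset of $\Theta$ and every polynomially bounded loss. It also transfers efficient algorithms and computational hardness.

In Section 2 we prove the first half of (1.3), which turns lower bounds for means into lower bounds for correlations. The main tool converts a Gaussian observation of a matrix into a Gaussian observation of a polynomial in that matrix. We also show that the result can fail when $v\to\infty$, even with $1+\varepsilon$ replaced by any constant. We leave open the range between (1.1) and bounded $v$.

In Section 3 we prove the second half, which turns procedures for means into procedures for correlations. The difficulty is that a single observation cannot be split into independent parts. We obtain a weak independent observation as the fixed point of a contraction, whose analysis is in the Appendix. We then apply the result to textures. The exponents in the running times depend on $\delta$ and $D$, and we make no attempt to keep them small.

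## 2. Lower bounds

Constants may depend on $\delta,a,b,\varepsilon,D$, and $n$ is assumed large. For a random variable $Z\ge0$, we write $Z\prec z$ if $(\mathbb EZ^q)^{1/q}\le C_{q,\eta}\,n^\eta z$ for all $q\ge1$ and $\eta>0$. This relation is preserved by sums and products. It implies that, for each $\eta>0$, $Z\le n^\eta z$ *with overwhelming probability* (w.o.p.), that is, with failure probability $O(n^{-D})$ for every $D$. An error is *negligible* if it can be made $O(n^{-D})$, for any prescribed $D$, by choosing the constants of the construction. The letters $\xi,\zeta$ denote independent standard normal vectors.

### 2.1. Linear maps

We use four standard facts.

**Splitting.** An observation $\mathcal N(\theta,\mathcal J^{-1})$ yields independent observations $\mathcal N(\theta,\mathcal J_i^{-1})$ whenever $\sum_i\mathcal J_i\preceq\mathcal J$.

**Padding.** Suppose that $Y\sim\mathcal N(E,C)$, that $T$ is a known linear map, and that $TCT^T\preceq s^2I$. Then $TY+(s^2I-TCT^T)^{1/2}\xi\sim\mathcal N(TE,s^2I)$.

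**Total variation** [8]. The distance between $\mathcal N(\mu,C)$ and $\mathcal N(\mu',C')$ is at most
$$|C^{-1/2}(\mu-\mu')|+2|C^{-1/2}C'C^{-1/2}-I|.$$

**Gaussian series** [19, Theorem 1.5]. For fixed matrices $B_i$ of dimensions at most $n$,
$$\Big\|\sum_i\xi_iB_i\Big\|\prec\Big\|\sum_iB_iB_i^T\Big\|^{1/2}+\Big\|\sum_iB_i^TB_i\Big\|^{1/2}.\tag{2.1}$$
By Jensen's inequality, the moments of the left side can only decrease if $\xi$ is replaced by a centered Gaussian vector with covariance $\preceq I$.

For $z\in\mathbb R^n$, define $M(z):\mathcal V\to\mathbb R^n$ by $M(z)H=Hz$. Note that
$$|M(z)|^2=\sum_j|A_jz|^2\le v|z|^2.\tag{2.2}$$

**Lemma 2.1.** *Let $B_1,B_2,B_3$ be fixed $n\times n$ matrices of norm $O(1)$, and let $\xi,\xi',W$ be independent. Then:*

*(a) $\|W\|\prec\sqrt v$, $\ \|M(B_1\xi)\|\prec1$, and $\|M(B_1WB_2\xi)\|\prec\sqrt v$.*

*(b) $Q(\xi,\xi'):=M(B_1\xi)^TB_2M(B_3\xi')$ satisfies $\|Q(\xi,\xi')\|\prec\sqrt v$.*

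*(c) $\|Q(\xi,\xi)-\mathbb EQ(\xi,\xi)\|\prec\sqrt v$.*

*Proof.* We may assume $\|B_i\|\le1$.

(a) The first bound is (2.1). If $c_i$ are the columns of a matrix $B$ with $\|B\|\le1$, then
$$\sum_iM(c_i)M(c_i)^T=\sum_jA_jBB^TA_j\preceq vI,\qquad\sum_i|M(c_i)H|^2=|HB|^2\le|H|^2 .$$
So (2.1) gives the second bound. The third follows from the first two by conditioning on $W$.

(b) Condition on $\xi$, put $L=M(B_1\xi)^TB_2$, and apply (2.1) to the series in $\xi'$. By the preceding display, one variance term is at most $v\|L\|^2\prec v$. The other is at most $\sup_{|H|=1}|LH|^2$, where $LH$ is the composition of $L$ with the matrix $H$. Now
$$|LH|^2=|HL^T|^2=\mathbb E_W|HB_2^TWB_1\xi|^2\le|H|^2\,\mathbb E_W\|M(B_2^TWB_1\xi)\|^2,$$
and the last expectation is $\prec v$ by (a).

(c) By Jensen's inequality it suffices to bound
$$Q(\xi,\xi)-Q(\xi',\xi')=\tfrac12Q(\xi+\xi',\xi-\xi')+\tfrac12Q(\xi-\xi',\xi+\xi').$$
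Each term on the right has the law of $Q(\xi,\xi')$. ∎

### 2.2. Polynomial maps

Let $F:\mathcal V\to\mathbb R^m$, with $m\le n$, be a random polynomial map. We say that $F$ has *slope* $L$ at radius $r$ if its derivative satisfies $\|F'(H)\|\prec L$ uniformly over deterministic $H\in\mathcal V$ with $\|H\|\le r$. The derivative is measured as a map between Euclidean spaces, while the radius is measured in operator norm. No bound on a supremum over $H$ is required.

**Lemma 2.2.** *Let $r\le1\le\sigma$ with $\sigma\sqrt v=O(r)$, and fix $\eta>0$. Let $F$ have bounded degree and slope $L$ at radius $r$. Let $Y=E+\sigma W$ be independent of $F$, where $E\in\mathcal V$ is unknown and $\|E\|\le r$. If $s\ge n^\eta\sigma L$, then from $F$ and $Y$ one can generate in polynomial time a vector $Z$ such that*
$$\mathbb E\,\mathrm{TV}\big(\mathrm{Law}(Z\mid F),\ \mathcal N(F(E),s^2I)\big)\quad\text{is negligible.}$$

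*Proof.* Fix $D$ and put $\kappa=\sigma L/s\le n^{-\eta}$. Since $|E|\le\sqrt n$, we have $|F(E)-F(0)|/s\prec\kappa\sqrt n$. So if $\eta\ge D+1$ we may output $F(0)+s\xi$. It therefore suffices to deduce the claim for $\eta$ from the claim for $3\eta/2$ and all degrees.

Write $F(H)=F(0)+\sum_{k=1}^KF_k(H,\dots,H)$, with $F_k$ symmetric and multilinear. Suppose $\|H_i\|\le r$. By interpolation in $t\mapsto F'(tH)$ and polarization, $F_k(\cdot,H_2,\dots,H_k)$ is a bounded linear combination of values of $F'$ in the ball of radius $r$. Homogeneity and conditioning then give
$$\|F_k(\cdot,H_2,\dots,H_k)\|\prec L\prod_{i=2}^k(r_i/r)\tag{2.3}$$
whenever $(H_2,\dots,H_k)$ is independent of $F$ and $\|H_i\|\prec r_i$.

Split $Y$ into independent copies $Y_j=E+\sigma W_j$, $j\le K+1$, absorbing a constant factor into $\sigma$. Then $\|Y_j\|\prec r$. For $j\le K$, define the linear map
$$T_j(H)=\sum_{k\ge j}F_k(Y_1,\dots,Y_{j-1},\,\cdot\,,H,\dots,H).$$
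By (2.3), $\|T_j(H)\|\prec L$ for $\|H\|\le r$. Telescoping gives
$$F(0)+\sum_kF_k(Y_1,\dots,Y_k)=F(E)+\sigma\sum_jT_j(E)W_j.\tag{2.4}$$

The noise in (2.4) has a covariance that depends on $E$, so we pad it with a polynomial in $E$. Let $s_0^2=s^2/(K+1)$, and let $1+q(x)$ be the Taylor polynomial of $\sqrt{1-x}$ of a large fixed degree $l$. Put
$$B_j(H)=s_0\,q\big(\sigma^2T_j(H)T_j(H)^T/s_0^2\big),\qquad F^\flat(H)=\sum_{j\le K}B_j(H)\xi_j .$$
Adding $s_0\sum_j\xi_j+F^\flat(E)$ to (2.4) gives
$$F(E)+\sum_{j\le K}\big[\sigma T_j(E)W_j+(s_0I+B_j(E))\xi_j\big].$$
Condition on $F$ and on $(W_i,\xi_i)_{i<j}$. The $j$th bracket is then centered Gaussian with covariance $s_0^2\{x+(I+q(x))^2\}$, where $x=\sigma^2T_j(E)T_j(E)^T/s_0^2$. Its distance from $\mathcal N(0,s_0^2I)$ is
$$O(\sqrt n\,\|x\|^{l+1})\prec\sqrt n\,\kappa^{2l+2},$$
which is negligible. It remains to generate $F^\flat(E)+s_0\xi$ from $Y_{K+1}$, which is independent of $F^\flat$. We claim that $F^\flat$ has slope $\kappa L$. This replaces $\kappa$ by $O(\kappa^2)$, so the induction hypothesis applies and finishes the proof.

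To prove the claim, fix $H$ and $j$. Write $B'[G]$ and $T'[G]$ for the derivatives of $B_j$ and $T_j$ at $H$ in the direction $G$. The map $G\mapsto B'[G]\xi_j$ is a Gaussian series in $\xi_j$. Its two variance terms are at most
$$\sup_{|G|=1}|B'[G]|^2\qquad\text{and}\qquad\mathbb E_W\|B'[W]\|^2 .$$
By the product rule, in both the Frobenius and the operator norm, $B'[G]$ is at most $Z_0$ times $T'[G]$, where
$$Z_0=O\Big(s_0\sum_{i=1}^l(\sigma/s_0)^{2i}\|T_j(H)\|^{2i-1}\Big)\prec\sigma\kappa .$$
By (2.3), $\|T'[W]\|\prec L\sqrt v/r$. Since the $F_k$ are symmetric, $T'[G]W=T'[W]G$. Hence
$$|T'[G]|^2=\mathbb E_W|T'[W]G|^2\le|G|^2\,\mathbb E_W\|T'[W]\|^2 .$$
So (2.1) bounds the slope by $\sigma\kappa L\sqrt v/r=O(\kappa L)$, as claimed.

The recursion has bounded depth, and all polynomials involved have bounded degree and therefore $n^{O(1)}$ coefficients. ∎

### 2.3. A general lower bound

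**Theorem 2.1.** *Under (1.1), $\mathcal G_{1+\varepsilon}\rightsquigarrow\mathcal P$ in both models.*

*Proof.* Put $E=\theta-\hat\theta$. By Lemma 2.1(a), $\|E\|\le r$ w.o.p. We condition on such a pilot and write
$$B=\hat\theta^{-1/2},\qquad\tilde E=BEB,\qquad\mathcal I=\mathcal I_{\hat\theta}.$$
Let $\omega=1$ in the covariance model and $\omega=-1$ in the precision model. Since $\Sigma=\hat\theta^{\omega/2}(I+\tilde E)^\omega\hat\theta^{\omega/2}$, it suffices to generate $\mathcal N(0,(I+\tilde E)^\omega)$.

We first match the linear term. Take a large constant $N$, let $\gamma=1/((N-1)(1-h^2))$, and consider the chain
$$z_1=N^{-1/2}\xi_1,\qquad z_{k+1}=z_k+\omega\gamma\tilde Ez_k+N^{-1/2}\xi_{k+1},\quad k<N .$$
The covariance of $z_k$ is $(k/N)(I+O(r))$. That of $z_N$ is $c(\tilde E)$, where
$$c(x)=\frac1N\sum_{i=0}^{N-1}(1+\omega\gamma x)^{2i}.$$
Step $k$ requires a noisy value of $T_kE$, where $T_kH=\gamma BHBz_k$. We have
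$$\mathbb E|T_kH|^2=2\gamma^2(k/N)(1+O(r))\,\mathcal I(H).$$
By Lemma 2.1(c), $T_k^TT_k\preceq(t_k/N)\,\mathcal I$ w.o.p., where $t_k=(2+\varepsilon/4)\gamma^2k$. On this event, padding a copy of $Y-\hat\theta$ with precision $t_k\mathcal I$ performs the step exactly. For $N$ large,
$$\sum_{k<N}t_k=(1+\varepsilon/8)\gamma^2N(N-1)\le1+\varepsilon/2 .$$
So splitting supplies all these copies, together with one further copy $E+\sigma W$.

We now correct the higher-order terms. The function
$$g(x)=\left(\frac{(1+x)^\omega-h^2}{(1-h^2)\,c(x)}\right)^{1/2}-1$$
is analytic and bounded in a fixed disc around zero. Our choice of $\gamma$ gives $g(0)=g'(0)=0$. Let $g_K$ be its Taylor polynomial of degree $K$, and set
$$F(H)=\sqrt{1-h^2}\;g_K(BHB)\,z_N .$$
The derivative of $F$ in the direction $G$ is a bounded combination of terms $(BHB)^iBGB(BHB)^jz_N$ with $i+j\ge1$. By Lemma 2.1(a), $F$ has slope $r$ at radius $r$. Since $\sigma r=h^7$, Lemma 2.2 generates $F(E)+h\xi$ from the last copy. Finally, $\sqrt{1-h^2}\,z_N+F(E)+h\xi$ is centered Gaussian with covariance
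$$(1-h^2)(I+g_K(\tilde E))^2c(\tilde E)+h^2I=(I+\tilde E)^\omega+O(r^{K+1}).$$
The error is negligible for $K$ large. ∎

### 2.4. The case of large $v$

Some condition such as (1.1) is needed. In the next example $v\asymp d/m$, and when $v\to\infty$ no constant multiple of the Fisher information is enough.

**Proposition 2.1.** *Take the covariance model with $\mathcal V=\{I_m\otimes H\}$, $\theta_0=I$, $a=1/2$ and $b=3/2$. Suppose $d\to\infty$ and $\tau m=o(d)$. Then any randomization of $\theta+\tau^{-1/2}W$ is, for some $\theta\in\Theta$, at total variation distance $1-o(1)$ from $\mathcal N(0,\theta)$.*

*Proof.* Let $G$ be a $d\times d$ GOE matrix with off-diagonal variance one. Put $H=\alpha G$ with $\alpha=1/(8\sqrt d)$. Then $\theta=I_m\otimes(I+H)$ belongs to $\Theta$ with probability tending to one. Consider the task of finding a unit vector $u$ with $u^THu\ge1/128$.

Let $x\sim\mathcal N(0,I+H)$ be the first block of $X$. Then
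$$x^THx=\operatorname{tr}H+\operatorname{tr}H^2+O_P(\sqrt d)=d/64+o_P(d),\qquad|x|^2=d+o_P(d).$$
So $u=x/|x|$ succeeds with probability tending to one.

The Gaussian observation amounts to $Y=H+\nu G'$, where $\nu^2=1/(2\tau m)$ and $G'$ is an independent copy of $G$. We have
$$H=\frac{\alpha^2}{\alpha^2+\nu^2}\,Y+H',$$
where $H'$ is independent of $Y$ and is a GOE matrix scaled by at most $\alpha$. The first term has norm $O_P(\sqrt d\,\alpha^2/\nu)=O_P(\sqrt{\tau m/d})$, which tends to zero. For any unit vector $u$ chosen from $Y$, we also have $u^TH'u=o_P(1)$. Hence every procedure based on $Y$ fails with probability tending to one. ∎

## 3. Near-optimal procedures

We now start from $X$. Suppose that $X'\sim\mathcal N(0,\Sigma+(s-\tau)I)$, and form $U=X'+\sqrt\tau\,\xi$. With $G=(\Sigma+sI)^{-1}$, Gaussian conditioning gives
$$\xi=\sqrt\tau\,GU+\tilde\xi,\qquad\tilde\xi\sim\mathcal N(0,I-\tau G)\ \text{ independent of }U.\tag{3.1}$$
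The noise that we added, and therefore know, is the response in a regression on $U$ with coefficient $G$. Repeating this many times yields a sequence of regressions that together carry almost all the Fisher information. But $G$ is nonlinear in $\theta$. Lemma 2.2 can remove the nonlinear part, provided that we have a Gaussian observation of $\theta$ that is independent of the regressions.

### 3.1. A weak independent observation

The next result supplies such an observation while adding only a vanishing amount of noise to $X$.

**Proposition 3.1.** *Assume (1.1). In both models, for every $D$ there are an integer $J$ and a polynomial-time algorithm that turns $X$ into a pair whose law is within $O(n^{-D})$ of*
$$\mathcal N\big(\theta,\tfrac12\sigma^2\,\mathrm{Id}\big)\otimes\mathcal N(0,\Sigma+JhI),$$
*uniformly over $\theta\in\Theta$.*

The proof is given in the Appendix.

### 3.2. A general upper bound

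**Theorem 3.1.** *Under (1.1), $\mathcal P\rightsquigarrow\mathcal G_{1-\varepsilon}$ in both models.*

*Proof.* By Proposition 3.1 and splitting, we may assume that we have three independent variables: $\hat\theta=\theta+\sigma W$, a second copy $\theta+\sigma W'$, and $X_0\sim\mathcal N(0,\Sigma+JhI)$. Condition on $\hat\theta$. As before, $E=\theta-\hat\theta$ has norm at most $r$ w.o.p. Let $\hat\Sigma$ be the covariance matrix corresponding to $\hat\theta$, and put $\hat G_s=(\hat\Sigma+sI)^{-1}$.

*Linearization.* For bounded $s$, the resolvent expansion reads
$$(\Sigma+sI)^{-1}=\hat G_s-\hat G_s\dot\Sigma(E)\hat G_s+\Psi_s(E).$$
In the covariance model,
$$\dot\Sigma(H)=H,\qquad\Psi_s(H)=\sum_{l\ge2}(-\hat G_sH)^l\hat G_s.$$
In the precision model, with $V_s=(I+s\hat\theta)^{-1}$,
$$\dot\Sigma(H)=-\hat\Sigma H\hat\Sigma,\qquad\Psi_s(H)=\sum_{l\ge2}(-s)^{l-1}(V_sH)^lV_s .$$
In an eigenbasis of $\hat\Sigma$, with eigenvalues $\mu_i$, define the quadratic form
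$$\mathcal K_s(H)=\sum_{i,j}\frac{\dot\Sigma(H)_{ij}^2}{(\mu_i+s)^2(\mu_j+s)}=-\frac{d}{ds}\ \frac12\sum_{i,j}\frac{\dot\Sigma(H)_{ij}^2}{(\mu_i+s)(\mu_j+s)}.\tag{3.2}$$
It decreases in $s$, and $\int_0^\infty\mathcal K_s\,ds=\mathcal I_{\hat\theta}$.

*The regressions.* Let $\bar s$ be a large constant and $\tau$ a large negative power of $n$. For $1\le k\le\bar s/\tau$, put
$$X_k=X_{k-1}+\sqrt\tau\,\xi_k,\qquad s_k=Jh+k\tau,\qquad T_kH=-\hat G_{s_k}\dot\Sigma(H)\hat G_{s_k}X_k .$$
Then $\mathbb E|T_kH|^2=(1+O(r))\,\mathcal K_{s_k}(H)$, and the eigenvalues of $\mathcal K_{s_k}$ are bounded away from zero and infinity. Set $w_k=(1-\varepsilon/4)\mathcal K_{s_k}$. By Lemma 2.1(c), w.o.p. $T_k^TT_k\succeq w_k$ for all $k$. By (3.2), for $\bar s$ large,
$$w:=\sum_k\tau w_k\succeq(1-\varepsilon/2)\,\mathcal I_{\hat\theta}.$$

Define $Q_k=w_k(T_k^TT_k)^{-1}T_k^T$ if $T_k^TT_k\succeq w_k$, and $Q_k=0$ otherwise. In the first case $Q_kT_k=w_k$, and in both cases $Q_kQ_k^T\preceq w_k$. We compute
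$$Z=\sum_k\sqrt\tau\,\Big[Q_k\big(\xi_k-\sqrt\tau\,\hat G_{s_k}X_k\big)+(w_k-Q_kQ_k^T)^{1/2}\zeta_k\Big].$$
By (3.1), w.o.p. $Z=wE+F_\infty(E)+\Xi$, where
$$F_\infty(H)=\sum_k\tau Q_k\Psi_{s_k}(H)X_k,\qquad\Xi=\sum_k\sqrt\tau\,\big[Q_k\tilde\xi_k+(w_k-Q_kQ_k^T)^{1/2}\zeta_k\big].$$

Reveal the terms of $\Xi$ in decreasing order of $k$. Given $X_k$ and the variables with larger indices, the $k$th bracket is centered Gaussian with covariance $w_k+O(\tau)$. Its Kullback–Leibler divergence from $\mathcal N(0,w_k)$ is $O(n\tau^2)$. By the chain rule and Pinsker's inequality, $\Xi$ is within $O(\sqrt{n\tau})$ of $\mathcal N(0,w)$, which is negligible.

*Removing the nonlinear part.* Let $F$ be $F_\infty$ truncated at a large fixed degree $K$. Then $|F_\infty(E)-F(E)|\prec\sqrt n\,r^{K+1}$. Each term of $F$ has degree at least two, $\|Q_k\|=O(1)$, and $\sum_k\tau\le\bar s$. So Lemma 2.1(a) and Minkowski's inequality show that $F$ has slope $r$ at radius $r$.

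The second copy gives $E+\sigma W'$, independently of all the $X_k$ and $\zeta_k$. Lemma 2.2 therefore generates $F(E)+h\xi$, with $\xi$ independent of these variables. Subtract this vector from $Z$. The noise $h\xi$ absorbs the truncation error, so the result is within negligible distance of $\mathcal N(wE,\,w+h^2\mathrm{Id})$.

Multiply by $w^{-1}$ and add $\hat\theta$. We obtain a Gaussian observation of $\theta$ with known covariance
$$w^{-1}+h^2w^{-2}\preceq\big((1-\varepsilon)\mathcal I_{\hat\theta}\big)^{-1}.$$
Adding independent noise gives the second observation of $\mathcal G_{1-\varepsilon}$. ∎

### 3.3. Noise with a fixed covariance

In most applications the pilot can be discarded.

**Corollary 3.1.** *Assume (1.1). Let $\Theta'\subset\Theta$, and let $\mathcal I_-,\mathcal I_+$ be known positive definite forms with $\mathcal I_-\preceq\mathcal I_\theta\preceq\mathcal I_+$ for all $\theta\in\Theta'$. Then, on $\Theta'$,*
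$$\mathcal N\big(\theta,((1+\varepsilon)\mathcal I_+)^{-1}\big)\ \rightsquigarrow\ \mathcal P\ \rightsquigarrow\ \mathcal N\big(\theta,((1-\varepsilon)\mathcal I_-)^{-1}\big).$$

*Proof.* W.o.p. $\mathcal I_{\hat\theta}=(1+O(r))\mathcal I_\theta$, and the pilot has precision $\sigma^{-2}=o(1)$. Apply splitting and Theorems 2.1 and 3.1 with a smaller $\varepsilon$. ∎

On all of $\Theta$ we may take $\mathcal I_+=\mathrm{Id}/(2a^2)$ and $\mathcal I_-=\mathrm{Id}/(2b^2)$. If $\sup_{\Theta'}\|\theta-\theta_0\|\to0$, both forms may be taken to be $(1+o(1))\mathcal I_{\theta_0}$. The neighborhood is measured in operator norm, so it may contain pairs of distributions that are very far apart in total variation.

> *Up to an arbitrarily small change of noise level, weak correlations satisfying (1.1) are equivalent to a shift in the mean.*

### 3.4. Textured objects in a textured background

Consider (1.2) with $\ell\ge n^\delta$, so that (1.1) holds. For $u,\beta\in\mathbb R^{\mathcal R}$, define the symbol and the Whittle information by
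$$f_u(\omega)=2\sum_{y\in\mathcal R}u_y\cos(y\cdot\omega),\qquad\mathcal J_\beta(u)=\frac1{8\pi^2}\int_{[-\pi,\pi]^2}\Big(\frac{f_u}{f_\beta}\Big)^2d\omega .$$

**Lemma 3.1.** *Suppose $\theta(\beta)\in\Theta$ and $a\le f_{\beta_i}\le b$ for every tile $i$. Then, uniformly in $\beta$ and $u=(u_i)$,*
$$\mathcal I_{\theta(\beta)}(\theta(u))=(1+o(1))\,\ell^2\sum_i\mathcal J_{\beta_i}(u_i).$$

*Proof.* Write $\theta=\theta(\beta)$ and $H=\theta(u)$. Fix $\eta>0$ and a polynomial $q$ with $|xq(x)-1|\le\eta$ on $[a,b]$. Then
$$\tfrac12\operatorname{tr}\big(q(\theta)Hq(\theta)H\big)=(1+O(\eta))\,\mathcal I_\theta(H).$$
The diagonal entry of $q(\theta)Hq(\theta)H$ at a pixel depends only on coefficients within a bounded distance of that pixel. For all but $O(\ell)$ pixels of tile $i$, it therefore equals the stationary value
$$(2\pi)^{-2}\int\big(q(f_{\beta_i})f_{u_i}\big)^2=2(1+O(\eta))\,\mathcal J_{\beta_i}(u_i).$$
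The remaining entries contribute $O(\ell\sum_i|u_i|^2)$ in total. Since $\mathcal J_\beta(u)\asymp|u|^2$, letting $n\to\infty$ and then $\eta\to0$ proves the lemma. ∎

By (1.3), the image is thus equivalent, up to a factor $1\pm\varepsilon$, to an experiment with conditionally independent tiles. After the pilot, one observes each $\beta_i$ in Gaussian noise with precision $\ell^2\mathcal J_{\hat\beta_i}$. This covers unknown backgrounds, several objects, and contrasts of constant size.

For a concrete statement, fix a background $\beta^\circ$ with $f_{\beta^\circ}>0$ and a direction $u\ne0$. Let $\mathcal C$ be any class of sets of tiles, and test
$$H_0:\ \beta_i=\beta^\circ\ \text{for all }i\qquad\text{vs.}\qquad H_1:\ \beta_i=\beta^\circ+\rho\,u\,\mathbf 1\{i\in S\}\ \text{for some }S\in\mathcal C .$$
Let $R^{\rm corr}(\rho)$ be the minimax risk, where the risk of a test is its type I error plus its largest type II error. Let $R^{\rm mean}(\mu)$ be the minimax risk of testing $\mathcal N(0,I)$ against $\{\mathcal N(\mu\mathbf 1_S,I):S\in\mathcal C\}$, with one coordinate per tile.

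**Corollary 3.2.** *Let $\rho\to0$ and put $\mu=\rho\,\ell\sqrt{\mathcal J_{\beta^\circ}(u)}$. In both models, for every class $\mathcal C$ and all fixed $\varepsilon$ and $D$,*
$$R^{\rm mean}((1+\varepsilon)\mu)-O(n^{-D})\ \le\ R^{\rm corr}(\rho)\ \le\ R^{\rm mean}((1-\varepsilon)\mu)+O(n^{-D}).$$

*Proof.* Take $\theta_0=\theta(\beta^\circ)$, and let $\mathcal V$ consist of the matrices $\theta((x_iu)_i)$ with real $x_i$. Passing to a subspace does not increase $v$. Choose $a,b$ so that $a<\min f_{\beta^\circ}$ and $\max f_{\beta^\circ}<b$. Since $\|\theta-\theta_0\|=O(\rho)$, all the hypotheses lie in $\Theta$ for large $n$. By Lemma 3.1, the Fisher information at each of them is $(1+o(1))\ell^2\mathcal J_{\beta^\circ}(u)\sum_ix_i^2$. Now apply Corollary 3.1. ∎

For example, let there be $m\to\infty$ tiles, and let $\mathcal C$ consist of all sets of $\lfloor m^{1-\alpha}\rfloor$ tiles, where $1/2<\alpha<1$. By [9, 13], the detection threshold is
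$$\rho^2\sim\frac{2c(\alpha)\log m}{\ell^2\mathcal J_{\beta^\circ}(u)},\qquad c(\alpha)=\begin{cases}\alpha-1/2,&\alpha\le3/4,\\(1-\sqrt{1-\alpha})^2,&\alpha>3/4.\end{cases}$$
The bounds of [1] for matchings, spanning trees and cliques transfer in the same way.

Objects need not be exact unions of tiles. Changing the coefficients by $O(\rho)$ at $k$ pixels changes the law of $X$ by $O(\rho\sqrt k)$ in total variation. So Corollary 3.2 holds with error $o(1)$ for regions that differ from unions of tiles in $o(\rho^{-2})$ pixels.

> *A faint textured object in a textured background is as hard to detect as an elevated mean on the same region.*

## Appendix: Proof of Proposition 3.1

Put $X^0=X$ and $X^j=X^{j-1}+\sqrt h\,\xi^j$ for $1\le j\le J$. The algorithm has rounds $j=2,\dots,J$. Round $j$ takes an input $Y\in\theta_0+\mathcal V$ and produces the input of the next round, using $X^j$, $\xi^j$ and fresh randomness. Call the input of round $j$ *exact* if it has law $\mathcal N(\theta,\frac12\sigma^2\mathrm{Id})$ and is independent of $(X^{j-1},\dots,X^J)$.

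There are four steps. The first three construct a round that preserves exactness. The fourth shows that the round is a contraction, so that the algorithm may be started from $\theta_0$. We write $E=\theta-\theta_0$ and $\lambda=h^{-1/2}$. The constant $J$ is chosen first, and a degree $K$ afterwards.

**Step 1: an identity that is affine in $\theta$.** Fix $j$, and write $U=X^j$, $\xi=\xi^j$, $M=M(U)$ and $G=(\Sigma+jhI)^{-1}$. By (3.1), $\tilde\xi=\xi-\sqrt h\,GU$ has law $\mathcal N(0,I-hG)$ and is independent of $(X^j,\dots,X^J)$. Define
$$(P,Q)=\begin{cases}(\theta+jhI,\ I)&\text{in the covariance model},\\(I+jh\theta,\ \theta)&\text{in the precision model.}\end{cases}$$
In both cases $PG=Q$, so that
$$P\xi-\sqrt h\,QU=P\tilde\xi .\tag{A.1}$$
The covariance of $P\tilde\xi$ is $P(P-hQ)$. Completing the square, this equals $\Gamma^2-cI$ with $\Gamma=\alpha\theta+\alpha'I$. In the two models, respectively,
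$$(\alpha,\alpha',c)=\Big(1,\ (j-\tfrac12)h,\ \frac{h^2}4\Big),\qquad(\alpha,\alpha',c)=\Big(h\sqrt{j(j-1)},\ \frac{2j-1}{2\sqrt{j(j-1)}},\ \frac1{4j(j-1)}\Big).$$

Apply $M^T$ to (A.1). The left side becomes $m_0+T_0E+\sqrt h\,\Lambda E$, where $m_0$ is its known value at $\theta_0$ and
$$(\Lambda,T_0)=\begin{cases}\big(\mathrm{Id},\ M^TM(\xi)-\sqrt h\,\mathrm{Id}\big)&\text{in the covariance model},\\ \big(-M^TM,\ jh\,M^TM(\xi)\big)&\text{in the precision model.}\end{cases}$$
Thus
$$-m_0-T_0E=\sqrt h\,\Lambda E-M^TP\tilde\xi .\tag{A.2}$$
Since $U=X^{j-1}+\sqrt h\,\xi$, Lemma 2.1(b,c) gives $\|M^TM(\xi)-\sqrt h\,\mathrm{Id}\|\prec\sqrt v$. Hence $\|T_0\|\prec h^{3/2}$ in both models. The map $\Lambda$ is a function of $U$, and $\|\Lambda^{-1}\|=O(1)$ w.o.p. by Lemma 2.1(c).

Given $U$, the right side of (A.2) is a Gaussian linear observation of $E$. We use the input $Y$ for two purposes: to supply the small term $T_0E$, and to remove the dependence of the noise covariance on $\theta$.

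**Step 2: gates.** Let $W_1,\dots,W_{2K+1}$ be fresh standard Gaussian elements of $\mathcal V$ with average $\bar W$. Put
$$Y_i=Y+\sigma_1(W_i-\bar W),\qquad\sigma_1^2=(2K+1)\sigma^2/2 .$$
If $Y$ is exact, the $Y_i$ are independent $\mathcal N(\theta,\sigma_1^2\mathrm{Id})$. Let $\bar Y_i$ be the Euclidean projection of $Y_i$ onto the convex set $\{Y'\in\theta_0+\mathcal V:\|Y'\|\le2b\}$. For an exact input, $\bar Y_i=Y_i$ w.o.p.

The *gate* for a known linear map $T$ uses one new copy and a fresh standard normal vector $\xi'$. It returns
$$T(\bar Y_i-\theta_0)+\varphi(\sigma_1T)\,\xi',\qquad\varphi(T)=\big(I-\min(TT^T,\tfrac12)\big)^{1/2},$$
where the minimum is applied to the eigenvalues. For an exact input, this can be coupled to equal $TE+\mathcal N(0,I)$, unless the projection moves $Y_i$ or $\sigma_1^2\|T\|^2>1/2$.

The function $x\mapsto(1-\min(x^2,\frac12))^{1/2}$ is $1$-Lipschitz, and a Lipschitz function of a symmetric matrix has the same Lipschitz constant in Frobenius norm. Applying this to $\begin{pmatrix}0&T\\T^T&0\end{pmatrix}$ gives
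$$|\varphi(T)-\varphi(T')|\le\sqrt2\,|T-T'|.\tag{A.3}$$

We use the gate for $T_0$ once. We also use two other kinds of gates, to whose outputs we add the known contribution of $\alpha\theta_0+\alpha'I$.

- For $y\in\mathcal V$, the gate for $T_yH=\alpha HyU$ yields $\Gamma My+\mathcal N(0,I)$ in $\mathbb R^n$.
- For $z\in\mathbb R^n$, the gate for $T_zH=\lambda^{-1}\alpha M^THz$ yields $\lambda^{-1}M^T\Gamma z+\mathcal N(0,\mathrm{Id})$ in $\mathcal V$.

Let $\Phi$ denote the first of these followed by the second. With $B=\lambda^{-1}M^T\Gamma^2M$, it returns $\Phi(y)=By+\mathcal N(0,\mathrm{Id}+B/\lambda)$.

**Step 3: a round with an exact input.** Let $f(x)=\sum_{i\le K}f_ix^i$ be the Taylor polynomial of
$$\Big(1-x-\lambda^{-1}(1+x/\lambda)\sum_{i<K}x^{2i}\Big)^{1/2}.$$
This function is analytic and bounded in a fixed disc, so the $f_i$ are bounded. Draw a standard Gaussian $\zeta\in\mathcal V$ and run Horner's scheme
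$$y_K=\sqrt\lambda\,f_K\zeta,\qquad y_i=\sqrt\lambda\,f_i\zeta+\Phi(y_{i+1}),\quad i=K-1,\dots,0 .$$
Suppose for the moment that every gate returns exactly $TE+\mathcal N(0,I)$. Work on the event $\|M\|^2\le\lambda^{1/2}$, which holds w.o.p. and on which $\|B\|=O(\lambda^{-1/2})$. Given $(X^{j-1},\dots,X^J)$, the vector $y_0$ is centered Gaussian with covariance
$$\lambda f(B)^2+(\mathrm{Id}+B/\lambda)\sum_{i<K}B^{2i}=\lambda\big(\mathrm{Id}-B+O(\|B\|^{K+1})\big).$$
For $K$ large, this law is within negligible distance of $\mathcal N(0,\lambda\,\mathrm{Id}-M^T\Gamma^2M)$.

We check that the gates do behave in this way. Given $U$, each input $y$ is centered Gaussian with covariance $O(\lambda)$, and each input $z$ is centered Gaussian with covariance $O(\lambda^2)$. The comparison following (2.1), together with Lemma 2.1(a,b), gives $\|T_y\|\prec\sqrt{\lambda v}$ and $\|T_z\|\prec\sqrt v$ on the event above. Therefore, w.o.p.,
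$$\|T_y\|\le h^9,\qquad\|T_z\|\le h^9,\qquad\|T_0\|\le h^{5/4}.\tag{A.4}$$
Since $\sigma_1=O(1/h)$, the coupling of Step 2 succeeds at every gate w.o.p.

Let $o_0$ be the output of the gate for $T_0$. With a fresh vector $\xi''$, compute
$$Z=-m_0-o_0+y_0+\sqrt c\,M^T\xi''.$$
By (A.2), given $(X^j,\dots,X^J)$ and up to a negligible error, $Z$ is Gaussian with mean $\sqrt h\,\Lambda E$ and covariance
$$M^T(\Gamma^2-cI)M+\mathrm{Id}+(\lambda\,\mathrm{Id}-M^T\Gamma^2M)+cM^TM=(\lambda+1)\,\mathrm{Id}.$$
Hence $\theta_0+h^{-1/2}\Lambda^{-1}Z$ has conditional mean $\theta$ and a known conditional covariance of order $h^{-3/2}=o(\sigma^2)$. The round ends by adding independent Gaussian noise to raise this covariance to $\frac12\sigma^2\mathrm{Id}$. The covariance of the added noise depends only on $U$ and is $\succeq\mathrm{Id}$. (If $\Lambda$ is too ill conditioned for this, the round returns $\theta_0$.) Up to a negligible error, the output is exact for the next round.

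**Step 4: contraction.** Run the algorithm twice, with the same $X^j$ and the same auxiliary variables. The actual run starts from $\theta_0$. The second run, marked by a star and used only in the analysis, starts from an exact input. By Step 3, its final output together with $X^J$ has the required law up to a negligible error. Moreover, outside an event of negligible probability, it satisfies (A.4) and $\bar Y_i^*=Y_i^*$ in every round.

Consider a round whose two inputs are at distance $\Delta=|Y-Y^*|$. Projections are contractions, so
$$\bar Y_i-Y_i^*\in\mathcal V,\qquad|\bar Y_i-Y_i^*|\le\Delta,\qquad\|\bar Y_i\|\le2b .$$
The actual input may depend on $U$, so Lemma 2.1 cannot be applied to the vectors of the actual run. We use only the three deterministic properties just listed.

At a gate of the first kind, the two outputs differ by
$$(\alpha\bar Y_i+\alpha'I)M(y-y^*)+T_{y^*}(\bar Y_i-Y_i^*)+\big(\varphi(\sigma_1T_y)-\varphi(\sigma_1T_{y^*})\big)\xi'.$$
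Fix any $\eta>0$. The first term is $O(\|M\|\,|y-y^*|)$, and the second is at most $h^9\Delta$ by (A.4). The vector $\xi'$ is fresh, so (A.3) and (2.2) bound the third term, w.o.p., by $n^\eta\sigma_1\sqrt v\,\|M\|\,|y-y^*|$.

At a gate of the second kind, the difference is
$$\lambda^{-1}M^T(\alpha\bar Y_i+\alpha'I)(z-z^*)+T_{z^*}(\bar Y_i-Y_i^*)+\big(\varphi(\sigma_1T_z)-\varphi(\sigma_1T_{z^*})\big)\xi',$$
and the same bounds hold with $z$ in place of $y$.

Since $\|M\|\prec1$ and $\sigma_1\sqrt v=o(1)$, each gate multiplies the incoming discrepancy by at most $n^\eta$ and adds at most $h^9\Delta$. There are $2K$ such gates. Taking $\eta$ small, we get $|y_0-y_0^*|\le h^8\Delta$. Also $|o_0-o_0^*|\le h^{5/4}\Delta$. The outputs of the round therefore differ by at most
$$O(h^{-1/2})\,(h^{5/4}+h^8)\,\Delta\le h^{1/2}\Delta .$$

Initially $\Delta\le n^2$ w.o.p. So in the last round, before the final noise is added, the two runs differ by at most $n^2h^{(J-1)/2}$. This is at most $n^{-D}$ for $J$ large. The final noise is conditionally Gaussian with covariance $\succeq\mathrm{Id}$, so it turns this Euclidean bound into a bound in total variation, jointly with $X^J$. Since $X^J\sim\mathcal N(0,\Sigma+JhI)$, the actual output and $X^J$ form the required pair.

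It remains to note that each projection is a semidefinite program. It can be computed in polynomial time to any inverse polynomial accuracy, which adds only a negligible term to the recursion for $\Delta$. ∎
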